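\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{On the localized states of the Vlasov-Poisson system on the whole space around stable homogeneous equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solutions of the Vlasov-Poisson system on $\R^d\times\R^d$, $d\ge2$, that stay localized in a Maxwellian background. We show that their electric field is stationary. We then prove that every smooth localized steady state that is even in velocity, other than the Maxwellian, is linearly and nonlinearly unstable, whatever its size and shape. Such states exist in all dimensions, and in the plane their free energy can be arbitrarily small.
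\end{abstract}

\maketitle

\section{Introduction}

We consider electrons moving in a uniform background of ions in dimension $d\ge2$:
\begin{equation}\label{VP}
\left\{
\begin{aligned}
&\pa_tF+v\cdot\na_xF+\na_x\phi\cdot\na_vF=0,\qquad (x,v)\in\R^d\times\R^d,\\
&\Delta_x\phi=\int_{\R^d}F\,dv-1 .
\end{aligned}
\right.
\end{equation}
Far from the origin, $F$ is close to a homogeneous equilibrium $\mu(v)$, the main example being the Maxwellian $\mu=(2\pi)^{-d/2}e^{-|v|^2/2}$. The size of the perturbation is then measured by the conserved free energy
$$
\mathcal H(F)=\iint\Big(F\log\frac F\mu-F+\mu\Big)\,dx\,dv+\frac12\int|\na\phi|^2\,dx ,
$$
which makes the Maxwellian Lyapunov stable. The problem of \emph{Landau damping} is to decide whether the field $\na\phi$ also tends to zero.

For small and regular data, damping was proved on the torus by Mouhot and Villani \cite{MV}, and for a screened interaction on $\R^3$ by Bedrossian, Masmoudi and Mouhot \cite{BMM1}. For the Coulomb interaction on the whole space, the linear theory is due to Han-Kwan, Nguyen and Rousset \cite{HNR} and to Bedrossian, Masmoudi and Mouhot \cite{BMM2}. It exhibits plasma oscillations that disperse like $t^{-d/2}$. Nonlinear damping has since been obtained near the Poisson equilibrium in $\R^3$ \cite{IPWW} and in $\R^2$ \cite{IN}, and very recently near the Maxwellian in $\R^3$ \cite{Max}.

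Beyond this perturbative regime, the basic question is whether some \emph{coherent structure} can resist damping. In dimension one, the waves of Bernstein, Greene and Kruskal \cite{BGK} do. Lin and Zeng \cite{LZ} constructed periodic ones, also in higher dimensions, that are close to $\mu$ in low Sobolev norms. Instability is known for classes of one-dimensional periodic waves, see Guo and Strauss \cite{GS} and Lin \cite{Lin1,Lin2}. For structures that are localized in $\R^2$ or $\R^3$, the evidence that we know of comes from physics (see the review \cite{Hut}):
\begin{itemize}
\item without a magnetic field, they quickly disappear in simulations \cite{MN};
\item there is no localized steady state that depends on the particle energy alone \cite{KMO,NB};
\item spherical steady states depending on the angular momentum were found in \cite{NB}. They have infinite free energy, because they modify the distribution of the particles that come from infinity.
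\end{itemize}

Here we determine which localized structures can exist and prove that the reversible ones are all unstable. We first state the result for the Maxwellian. The word \emph{localized} is defined in Section~\ref{sec-gen}.

\begin{thm}\label{thm1}
Let $d\ge2$ and let $\mu$ be the Maxwellian.
\begin{enumerate}
\item[i)] If a solution of \eqref{VP} stays localized around a Lipschitz path for all $t\in\R$, then its electric field does not depend on time.
\item[ii)] Let $F_*\neq\mu$ be a localized steady state that is even in $v$. Then the linearized system has at least $d$ independent purely growing modes. Moreover, there are $g\in C_c^\infty(\R^{2d})$ and $\eta>0$ such that, for all small $\delta>0$, the solution with data $(1+\delta g)F_*$ satisfies at some time $t\lesssim|\log\delta|$
\begin{equation}\label{escape}
\inf_{\widetilde F}\Big\|\int_{\R^d}v\,\big(F(t)-\widetilde F\big)\,dv\Big\|_{L^2_x}\ \ge\ \|\pa_t\na\phi(t)\|_{L^2_x}\ \ge\ \eta .
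\end{equation}
The infimum is taken over all localized steady states $\widetilde F$.
\item[iii)] Steady states as in ii) exist. If $d=2$, they can be chosen with $\mathcal H(F_*)+\|F_*/\mu-1\|_{L^\infty}$ arbitrarily small.
\end{enumerate}
\end{thm}

\begin{rem}
The Maxwellian is thus the only stable localized steady state that is even in $v$. No smallness or spatial symmetry is required in ii). Nothing is assumed on the monotonicity of $F_*$ or on the motion of the trapped particles, which may be chaotic. The infimum in \eqref{escape} includes all the translates of $F_*$, so the instability is orbital.
\end{rem}

\begin{rem}
By iii), Landau damping fails in the plane for some data with arbitrarily small free energy, even if they are uniformly close to $\mu$.
\end{rem}

\begin{rem}
We do not prove decay of the electric field. In particular, we have not been able to settle nonlinear damping near the Maxwellian for small smooth localized data when $d\le2$. The instability of rough steady states, and of those that satisfy no reversibility condition, is also left open.
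\end{rem}

The instability comes from friction. We write the linearized system as a Volterra equation for the electric field. Its symbol $\A(\lambda)$ replaces the Penrose function $1-m_{VP}$ of \cite{HNR}. For real $\lambda>0$ it is a self-adjoint operator, which tends to the identity as $\lambda\to\infty$. Galilean invariance gives an exact formula for $\A(\lambda)$ on the translations of the steady field, from which we get
$$
\big\la\A(\lambda)\na\pa_i\phi_*,\na\pa_i\phi_*\big\ra\le-c\lambda+C\lambda^2 .
$$
The term $-c\lambda$ measures the momentum that the structure exchanges with the particles it deflects. When $d\ge2$ it never vanishes, because the X-ray transform is injective. An eigenvalue of $\A(\lambda)$ must then cross zero.

Finding growing modes by continuation in a real parameter $\lambda$, starting from a kernel produced by translations, is a method of Lin \cite{Lin1,Lin3}. That friction amplifies a hole in phase space was predicted by Dupree \cite{Dup} in dimension one. The high velocity limit of scattering is used as in Novikov \cite{Nov}. The proof of nonlinear instability follows the usual bootstrap around the fastest mode \cite{GS,Lin2}. In it we compare flows through the maximal function, as Crippa and De Lellis \cite{CDL} do, so that the Lyapunov exponents of the particles play no role.

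\section{Statement of the results with general assumptions}\label{sec-gen}

Theorem~\ref{thm1} holds for a class of radially decreasing backgrounds and under a weaker form of reversibility.

\medskip
\noindent{\sc Assumptions on the equilibrium.} We take $\mu(v)=\Psi(|v|^2/2)$ with $\int\mu\,dv=1$, where $\Psi\in C^\infty(\R)$ satisfies
\begin{equation}\label{Psi}
\Psi>0,\qquad\Psi'<0,\qquad|\Psi^{(j)}(h)|\le C_j(1+h)^{-(d+5)/2}\quad\text{for }h\ge0,\ j\ge0.
\end{equation}
This includes the Maxwellian and the power laws $c\,(1+|v|^2)^{-m}$ with $m\ge(d+5)/2$. For the latter, $\Psi$ is continued to $h<0$ in any smooth decreasing way.

\medskip
\noindent{\sc Localization assumptions.} A \emph{localized steady state} is a time-independent solution $(F_*,\phi_*)\in C^2\times C^3$ of \eqref{VP}, with $F_*\ge0$, such that
$$
H=\frac{|v|^2}2-\phi_*(x),\qquad G=F_*-\Psi(H)
$$
satisfy
\begin{equation}\label{loc}
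\sum_{j\le3}|\na^j\phi_*|\le C\la x\ra^{-d-1},\qquad\sum_{j\le2}|\na_{x,v}^jG|\le C\la x\ra^{-d-1}\la v\ra^{-d-3}.
\end{equation}
The function $G$ describes the trapped particles. If $\phi_*=0$, then $G$ is constant along straight lines and $F_*=\mu$.

A solution $(F,\phi)\in C^1\times C^2$ defined for all $t\in\R$ \emph{stays localized} around a Lipschitz path $\xi(t)$ if
\begin{equation}\label{loct}
|\phi|+|\na_{t,x}\phi|\le C\la x-\xi(t)\ra^{-d-1},
\end{equation}
and if $F-\mu\to0$ as $|x-\xi(t)|\to\infty$, uniformly in $(t,v)$.

\medskip
\noindent{\bf Assumption (R).} There are a closed subgroup $\Gamma$ of $O(d)$ and $Q\in O(d)$ such that $Qx\in\Gamma x$ for all $x$, and
$$
F_*(\gamma x,\gamma v)=F_*(x,v)\quad(\gamma\in\Gamma),\qquad F_*(Qx,-Qv)=F_*(x,v).
$$
The space of vectors fixed by $\Gamma$ has dimension $k\ge1$.

\medskip
States that are even in $v$ satisfy (R) with $\Gamma=\{I\}$, $Q=I$ and $k=d$. Axisymmetric states in $\R^3$ that are even in the meridional velocity satisfy (R) with $k=1$, even if they rotate: take for $Q$ the reflection in a meridian plane.

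Every $O(d)$-invariant steady state is even in $v$. To see this, fix a nonzero angular momentum and consider an orbit in the variables $(r,v_r)$. Either it has a turning point, and it is its own image under $v_r\mapsto-v_r$. Or it converges in one time direction to a point $(r_0,0)$, and so does its image. In both cases $F_*$ takes the same value on the orbit and on its image.

Our main result is the following.

\begin{thm}\label{thm2}
Assume \eqref{Psi}. Let $F_*\ne\mu$ be a localized steady state satisfying (R).
\begin{enumerate}
\item[i)] The linearized system has $k$ independent solutions $e^{\lambda_jt}(f_j,u_j)$ with $\lambda_j>0$. The fields $u_j$ are nonzero and in $L^2$, and $\la v\ra^{(d+3)/2}f_j\in L^2$.
\item[ii)] There are $g\in C_c^\infty(\R^{2d})$ and $\eta,C>0$ such that, for all small $\delta>0$, the classical solution with data $(1+\delta g)F_*$ exists up to a time $t\le C|\log\delta|$ at which \eqref{escape} holds.
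\end{enumerate}
\end{thm}

The next two theorems describe the structures that can exist. In both we assume \eqref{Psi}.

\begin{thm}\label{thm3}
\begin{enumerate}
\item[i)] If a solution stays localized around a Lipschitz path, then $\pa_t\phi=0$.
\item[ii)] Let $d\in\{2,3,4\}$. If a localized steady state satisfies $F_*\le\Psi(H)$ on $\{H>0\}$, then $F_*=\mu$.
\end{enumerate}
\end{thm}

Part i) excludes localized travelling waves and fields that are periodic or quasi-periodic in time. Part ii) needs no symmetry. It says that a deficit of trapped particles, which is what sustains a one-dimensional electron hole, is never enough in these dimensions.

\begin{thm}\label{thm4}
For every $d\ge2$ and all small $a>0$, there is a smooth, positive, $O(d)$-invariant localized steady state $F_*\neq\mu$ with $G$ compactly supported and $\|F_*-\mu\|_{L^\infty}\le C\sqrt a$. If $d=2$, then as $a\to0$
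$$
\|\na\phi_*\|_{L^2}\to0,\qquad\|F_*-\mu\|_{L^p}\to0\quad(1<p\le\infty).
$$
If moreover $\mu$ is the Maxwellian, then $\mathcal H(F_*)+\|F_*/\mu-1\|_{L^\infty}\le C\sqrt a$.
\end{thm}

Theorem~\ref{thm1} is contained in these three statements. Sections~\ref{sec-red}--\ref{sec-nl} are devoted to Theorem~\ref{thm2}. We prove Theorem~\ref{thm3} in Section~\ref{sec-rig} and Theorem~\ref{thm4} in the appendix.

\section{Reduction to a Volterra equation}\label{sec-red}

We fix a localized steady state. By \eqref{Psi} and \eqref{loc},
\begin{equation}\label{Fdec}
|\Psi'(H)|+\sum_{j\le2}|\na^j_{x,v}F_*|\le C\la v\ra^{-d-3}.
\end{equation}
Let $T=v\cdot\na_x+\na\phi_*\cdot\na_v$ and let $Z_s=(X_s,V_s)$ be its flow. It is symplectic, and it preserves $H$, $F_*$ and the Lebesgue measure. Let $\X$ be the closure in $L^2(\R^d)^d$ of $\{\na\chi:\chi\in C_c^\infty\}$, and let $\mathbb P$ be the orthogonal projection on $\X$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and the norm of $\X$, which we complexify when needed.

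With $F=F_*+f$ and $\na\phi=\na\phi_*+E$, the system becomes
\begin{equation}\label{pert}
\pa_tf+Tf+E\cdot\na_vf=-E\cdot\na_vF_*,\qquad E\in\X,\qquad\na\cdot E=\rho:=\int f\,dv .
\end{equation}
Let $Z^E_{t,s}=(X^E_{t,s},V^E_{t,s})$ be the flow from time $s$ to time $t$ in the field $\na\phi_*+E$. Then
\begin{equation}\label{Duh}
f(t)=f_0\circ Z^E_{0,t}-\int_0^t\big(E(s)\cdot\na_vF_*\big)\circ Z^E_{s,t}\,ds .
\end{equation}
Along this flow $\frac d{dt}H=V\cdot E$. For a large constant $C_0$, the quantity $(H+C_0)^{1/2}$ is comparable to $\la V\ra$, and its derivative is $O(\|E\|_{L^\infty})$. Hence, as long as $\int_0^t\|E\|_{L^\infty}\le1$, we have uniformly in time
\begin{equation}\label{flow}
\la V^E_{t,s}\ra\simeq\la v\ra,\qquad\iint\la v\ra^{-d-1}\,|b(X^E_{t,s})|^2\,dx\,dv\le C\|b\|_{L^2}^2 .
\end{equation}
The second estimate follows from the first because the flow preserves the measure. Both hold with a larger constant whenever $\int_0^t\|E\|_{L^\infty}$ is finite.

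We shall use two standard elliptic estimates, valid for $E\in\X$ with $\na\cdot E=\rho$ and $\ell>0$:
\begin{equation}\label{ell}
\begin{aligned}
\|E\|_{L^\infty}&\le C\big(\ell\|\rho\|_{L^\infty}+\ell^{-d/2}\|E\|\big),\\
\|\na E\|_{L^\infty}&\le C\big(1+\|E\|+\|\rho\|_{L^\infty}\log(2+\|\na\rho\|_{L^\infty})\big).
\end{aligned}
\end{equation}

\begin{lem}\label{lem-lwp}
Let $f_0\in C^2_c$ with $\iint f_0=0$. Then \eqref{pert} has a unique maximal classical solution such that $E$ is $C^1$ in time with values in $\X$, and such that $\la v\ra^{d+3}(f,\na f)$ in $L^\infty$ and $\la v\ra^{(d+3)/2}f$ in $L^2$ are locally bounded in time. It satisfies
\begin{equation}\label{Amp}
\pa_tE=-\mathbb P\int vf\,dv,
\end{equation}
and it continues as long as $\|E\|+\|E\|_{L^\infty}$ stays bounded.
\end{lem}

\begin{proof}
This is the classical iteration, see \cite{Rein}. The initial field $E_0$ is in $\X$ because $f_0$ has mean zero. Given $E$, bounded in $\X\cap W^{1,\infty}$, define $f$ by \eqref{Duh} and set $\widetilde E=E_0-\int_0^t\mathbb P\int vf\,dv\,ds$. Then $\na\cdot\widetilde E=\int f\,dv$. By \eqref{Fdec}, \eqref{flow} and \eqref{ell}, the stated norms of $f$ and the norm of $\widetilde E$ in $\X\cap W^{1,\infty}$ stay in a fixed ball for a short time.

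For two fields $E_1,E_2$, the difference $f_1-f_2$ solves a transport equation with source $-(E_1-E_2)\cdot\na_v(F_*+f_2)$. The weighted $L^2$ norm of this source is $O(\|E_1-E_2\|)$. So the iteration is a contraction in $C_t\X$ for a short time.

Finally, if $\|E\|+\|E\|_{L^\infty}$ is bounded, then $\rho$ is bounded by \eqref{Duh}. By \eqref{ell}, the quantity $y=\log(2+\|\la v\ra^{d+3}\na f\|_{L^\infty})$ then satisfies $y(t)\le C+C\int_0^ty$, and it cannot blow up.
\end{proof}

For $u\in\X$ and $\chi\in C_c^\infty$, define
\begin{equation}\label{Bdef}
\begin{aligned}
\la B^E_{t,s}u,\na\chi\ra&=-\iint u(x)\cdot\na_vF_*\,\big[\chi(X^E_{t,s})-\chi(x)\big]\,dx\,dv,\\
\la S^E(t),\na\chi\ra&=-\iint f_0\,\chi(X^E_{t,0})\,dx\,dv .
\end{aligned}
\end{equation}
The term $\chi(x)$ may be omitted, since $\int\na_vF_*\,dv=0$. Write the bracket as $\int_s^tV\cdot\na\chi(X)\,d\tau$ and use \eqref{Fdec} and \eqref{flow}. This shows that $B^E_{t,s}$ is an operator on $\X$ of norm at most $C(t-s)$. In the same way, with the Poincar\'e inequality at $t=0$, we get $\|S^E(t)\|\le C_{f_0}(1+t)$. Testing \eqref{Duh} against $\chi$ gives
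\begin{equation}\label{VoltNL}
E(t)+\int_0^tB^E_{t,s}E(s)\,ds=S^E(t).
\end{equation}

When the flow $Z^E_{t,s}$ is replaced by $Z_{t-s}$, we write $B_{t-s}$ and $S(t)$. The linearized system is then $E+B*E=S$, and its symbol is
\begin{equation}\label{Adef}
\A(\lambda)=I+\int_0^\infty e^{-\lambda s}B_s\,ds,\qquad\Re\lambda>0 .
\end{equation}
If $\A(\lambda)u=0$, then
\begin{equation}\label{mode}
f=-\int_0^\infty e^{-\lambda s}(u\cdot\na_vF_*)\circ Z_{-s}\,ds
\end{equation}
satisfies $(\lambda+T)f=-u\cdot\na_vF_*$, $\na\cdot u=\int f\,dv$ and $\la v\ra^{(d+3)/2}f\in L^2$. Thus $e^{\lambda t}(f,u)$ solves the linearized system.

\section{Properties of the symbol $\A$}\label{sec-sym}

\subsection{Fredholm property and symmetry}

\begin{prop}\label{prop-fred}
The operator $\A(\lambda)$ is holomorphic in $\Re\lambda>0$, and
\begin{equation}\label{Alarge}
\|\A(\lambda)-I\|\le\frac C{|\lambda|\Re\lambda}.
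\end{equation}
Moreover $\A=\A_0+\mathcal K$, where $\mathcal K(\lambda)$ is compact and
\begin{equation}\label{passive}
\Re\big(\lambda\la\A_0(\lambda)u,u\ra\big)\ge\Re\lambda\,\|u\|^2 .
\end{equation}
Consequently $\A(\lambda)$ is Fredholm of index zero and $\A^{-1}$ is meromorphic. For each $\sigma>0$, it has finitely many poles in $\Re\lambda\ge\sigma$.
\end{prop}

\begin{proof}
Integrating by parts in $s$, we get for $u,w\in\X$
\begin{equation}\label{current}
\la(\A(\lambda)-I)u,w\ra=-\frac1\lambda\int_0^\infty e^{-\lambda s}\iint(u\cdot\na_vF_*)\,\overline{(v\cdot w)\circ Z_s}\,dx\,dv\,ds .
\end{equation}
With \eqref{Fdec} and \eqref{flow}, this gives \eqref{Alarge}.

Let $\A_0-I$ and $\mathcal K$ be the contributions of $\Psi(H)$ and of $G$. We have $\na_v\Psi(H)=-|\Psi'(H)|\,v$, and $U_sh=h\circ Z_s$ is a unitary group on $L^2(|\Psi'(H)|\,dx\,dv)$. With $h=v\cdot u$, formula \eqref{current} reads
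$$
\lambda\la(\A_0-I)u,u\ra=\int_0^\infty e^{-\lambda s}(h,U_sh)\,ds .
$$
The right-hand side has nonnegative real part by the spectral theorem. This proves \eqref{passive}, so $\A_0$ is invertible.

For $\mathcal K$, it is enough to show that the contribution of $G$ to $B_s$ is compact for each $s$. Restrict the integral in \eqref{Bdef} to $|x|+|v|\le L$. By \eqref{loc}, the error is $O(s/L)$ in operator norm. The restricted integral is bounded by $C_{L,s}\|u\|\inf_c\|\chi-c\|_{L^2(\Omega)}$ for some ball $\Omega$. It therefore defines a compact operator, by the Rellich theorem. The last assertions follow from the analytic Fredholm theorem and \eqref{Alarge}.
\end{proof}

Under (R), the potential $\phi_*$ is $\Gamma$-invariant, so $B_s$ commutes with the action of $\Gamma$. Let $\X_\Gamma$ be the closure of the gradients of the $\Gamma$-invariant functions in $C_c^\infty$. It is the subspace of $\X$ fixed by $\Gamma$, and it is preserved by $B_s$.

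\begin{lem}\label{lem-sa}
Assume (R). For real $\lambda>0$, the operator $\A(\lambda)$ is self-adjoint on $\X_\Gamma$, and its essential spectrum is contained in $[1,\infty)$.
\end{lem}

\begin{proof}
Set $\{p,q\}=\na_xp\cdot\na_vq-\na_vp\cdot\na_xq$, and let $\psi,\chi\in C_c^\infty(\R^d)$ be real and $\Gamma$-invariant. The integral of $\{\psi\,\chi(X_s),F_*\}$ vanishes. Since $Z_s$ is symplectic and preserves $F_*$, we obtain
$$
\la B_s\na\psi,\na\chi\ra=-\iint\chi(X_s)\{\psi,F_*\}=\iint\psi\,\{\chi,F_*\}\circ Z_s=\iint\psi(X_{-s})\{\chi,F_*\}.
$$
The map $\iota(x,v)=(Qx,-Qv)$ preserves the measure and the functions $F_*,H,\psi,\chi$. It changes the sign of Poisson brackets, and $Z_{-s}\circ\iota=\iota\circ Z_s$. After this change of variables, the last integral becomes $-\iint\psi(X_s)\{\chi,F_*\}=\la B_s\na\chi,\na\psi\ra$. So $B_s$ is symmetric on $\X_\Gamma$.

If $u_n$ is a normalized sequence that converges weakly to zero, Proposition~\ref{prop-fred} gives $\liminf\la\A(\lambda)u_n,u_n\ra\ge1$. This proves the claim on the essential spectrum.
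\end{proof}

\subsection{Fast particles}

We state the next lemma for time-dependent potentials, since it is used again in Section~\ref{sec-rig}.

\begin{lem}\label{lem-fast}
Let $\phi\in C^2$ satisfy \eqref{loct}. Let $(X(t),V(t))$ be the characteristic equal to $(y,\nu\theta)$ at time $t_0$, where $|\theta|=1$. There is $\nu_0$, independent of $(t_0,y,\theta)$, such that for $\nu\ge\nu_0$
$$
|V(t)-\nu\theta|\le C/\nu,\qquad\tfrac d{dt}(X-\xi)\cdot\theta\ge\nu/4\qquad\text{for all }t\in\R,
$$
and the limits $V(\pm\infty)$ exist. If $b$ is continuous and $|b(t,x)|\le C\la x-\xi(t)\ra^{-2}$, then
\begin{equation}\label{xray}
\lim_{\nu\to\infty}\nu\int_\R b(t,X(t))\,dt=\int_\R b(t_0,y+\tau\theta)\,d\tau .
\end{equation}
\end{lem}

\begin{proof}
Take $\nu\ge4\|\dot\xi\|_{L^\infty}$. As long as $V\cdot\theta\ge\nu/2$, the function $(X-\xi)\cdot\theta$ increases at a rate at least $\nu/4$. Hence $\int|\na\phi(t,X)|\,dt\le C/\nu$, and for large $\nu$ the condition holds for all times. For \eqref{xray}, set $t=t_0+\tau/\nu$. Then $X(t)\to y+\tau\theta$ and $|X(t)-\xi(t)|\ge|\tau|/4-|y-\xi(t_0)|$, so dominated convergence applies.
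\end{proof}

We shall combine this lemma with the injectivity of the X-ray transform. If $d\ge2$, a continuous function that is $O(\la x\ra^{-d-1})$ and has zero integral on every line is zero. Indeed, integrating first in the direction $\theta$ shows that its Fourier transform vanishes on $\theta^\perp$, for every $\theta$.

For $|\omega|=1$, define
$$
D_\omega(s)=\iint|\Psi'(H)|\,\big|\omega\cdot(V_s-v)\big|^2\,dx\,dv .
$$
Since $V_s-v=\int_0^s\na\phi_*(X_\tau)\,d\tau$, we have $D_\omega(s)\le Cs^2$.

\begin{lem}\label{lem-fric}
If $\phi_*\ne0$, there are $c,C>0$ such that $D_\omega(s)\ge cs-C$ for all $s\ge0$ and $|\omega|=1$.
\end{lem}

\begin{proof}
By compactness it suffices to work near a given $\omega_0$. Since $\phi_*$ decays, $\omega_0\cdot\na\phi_*$ is not identically zero. It therefore has a nonzero integral on some line $y+\R\theta$. By Lemma~\ref{lem-fast}, we can fix $\nu$ large so that the orbit of $z_0=(y,\nu\theta)$ satisfies $\omega_0\cdot(V_{+\infty}-V_{-\infty})\neq0$.

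For $z$ near $z_0$, we have $V_t(z)\cdot\theta\ge\nu/2$ for all $t$, and $\int_{|t|\ge\tau}|\na\phi_*(X_t(z))|\,dt\le C/\tau$ for large $\tau$. So there are constants $\tau_0,c_0>0$ and a bounded neighborhood $\Sigma$ of $z_0$ in the hypersurface $\{(x-y)\cdot\theta=0\}$ such that
$$
\big|\omega\cdot\big(V_{t_2}(z)-V_{-t_1}(z)\big)\big|\ge c_0\qquad\text{for }z\in\Sigma,\quad t_1,t_2\ge\tau_0,\quad\omega\text{ near }\omega_0 .
$$
Each of these orbits crosses $\Sigma$ exactly once, and does so transversally. By the Liouville theorem, the set $\{Z_{-t}(z):z\in\Sigma,\ \tau_0\le t\le s-\tau_0\}$ has measure at least $c\,(s-2\tau_0)$. On this set $|\omega\cdot(V_s-v)|\ge c_0$. Moreover $H$ is bounded there, so $|\Psi'(H)|$ is bounded from below.
\end{proof}

\subsection{Zeroes of $\A$ on the real axis}

Set $\psi_\omega=\omega\cdot\na\phi_*$. This function is in $H^1\cap L^1$, so that $u_\omega=\na\psi_\omega\in\X$.

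\begin{prop}\label{prop-key}
For $\lambda>0$ and $|\omega|=1$,
\begin{equation}\label{key}
\la\A(\lambda)u_\omega,u_\omega\ra=-\frac{\lambda^3}2\int_0^\infty e^{-\lambda s}D_\omega(s)\,ds-\lambda^3\int_0^\infty e^{-\lambda s}\iint\omega\cdot(V_s-v)\;\omega\cdot\na_vG\;dx\,dv\,ds .
\end{equation}
If $\phi_*\neq0$, then $\la\A(\lambda)u_\omega,u_\omega\ra\le-c\lambda+C\lambda^2$, uniformly in $\omega$.
\end{prop}

\begin{proof}
Let $p=\omega\cdot\na_xF_*$ and $q=\omega\cdot\na_vF_*$. Differentiating the steady equations gives
$$
Tp=-u_\omega\cdot\na_vF_*,\qquad Tq=-p,\qquad\int p\,dv=\Delta\psi_\omega,\qquad\int q\,dv=0 .
$$
Therefore
\begin{equation}\label{Gal}
(\lambda+T)(p+\lambda q)=-u_\omega\cdot\na_vF_*+\lambda^2q .
\end{equation}
Set $\zeta=\int_0^\infty e^{-\lambda s}\psi_\omega(X_s)\,ds$. If $h$ and $Th$ are $O(\la v\ra^{-d-1})$, then $h=\int_0^\infty e^{-\lambda s}[(\lambda+T)h]\circ Z_{-s}\,ds$. Since $\psi_\omega\in L^1$, Fubini's theorem gives $\iint\zeta\,(\lambda+T)h=\iint\psi_\omega h$. Applying this to \eqref{Gal}, we find
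$$
-\|u_\omega\|^2=-\iint\zeta\,u_\omega\cdot\na_vF_*+\lambda^2\iint\zeta q .
$$
By \eqref{Bdef} and \eqref{Adef}, this says that $\la\A(\lambda)u_\omega,u_\omega\ra=-\lambda^2\iint\zeta q$.

Now $\psi_\omega(X_s)=\frac d{ds}\,\omega\cdot V_s$, so that
$$
\zeta=\lambda\int_0^\infty e^{-\lambda s}\,\omega\cdot(V_s-v)\,ds .
$$
We also have $q=-|\Psi'(H)|\,\omega\cdot v+\omega\cdot\na_vG$. The second term of $q$ produces the last term of \eqref{key}. For the first one, we write
$$
\iint|\Psi'(H)|\,(\omega\cdot v)\;\omega\cdot(V_s-v)=-\frac12D_\omega(s)+\frac12\iint|\Psi'(H)|\big((\omega\cdot V_s)^2-(\omega\cdot v)^2\big).
$$
Since the flow preserves $H$ and the measure, the last term equals
$$
\int_0^s\iint|\Psi'(H)|\,(\omega\cdot V_\tau)\,\psi_\omega(X_\tau)\,dx\,dv\,d\tau=s\iint|\Psi'(H)|\,(\omega\cdot v)\,\psi_\omega(x)\,dx\,dv .
$$
This integral converges absolutely, and it vanishes because the integrand is odd in $v$. We have proved \eqref{key}.

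Finally, $|V_s-v|\le C\la v\ra$ for all $s$, and $\la v\ra\na_vG\in L^1$. So the last term of \eqref{key} is $O(\lambda^2)$. By Lemma~\ref{lem-fric}, the first one is at most $-c\lambda+C\lambda^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2} i)]
Let $m_1(\lambda)\le\dots\le m_k(\lambda)$ be the first $k$ min-max values of $\A(\lambda)$ on $\X_\Gamma$. They are continuous in $\lambda>0$, and they are positive for large $\lambda$ by \eqref{Alarge}.

As $\omega$ runs through the vectors fixed by $\Gamma$, the fields $u_\omega$ form a subspace of $\X_\Gamma$. It has dimension $k$, since $u_\omega\ne0$ for $\omega\ne0$. By Proposition~\ref{prop-key}, $m_k(\lambda)<0$ for small $\lambda$.

Hence for each $j\le k$ there is $\lambda_j>0$ with $m_j(\lambda_j)=0$. By Lemma~\ref{lem-sa}, zero is an eigenvalue of $\A(\lambda_j)$. Its multiplicity is at least the number of indices $i$ with $\lambda_i=\lambda_j$. Formula \eqref{mode} gives the $k$ growing modes.
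\end{proof}

\section{Proof of Theorem~\ref{thm2} ii)}\label{sec-nl}

Let $\lambda_*$ be the largest real part of a pole of $\A^{-1}$ on $\X$. It is positive by part i), and it is attained by Proposition~\ref{prop-fred}. We take $f_0=\delta gF_*$, where $g\in C_c^\infty$ is real and $\iint gF_*=0$. From now on $S$ and $S^E$ denote the sources \eqref{Bdef} associated with $gF_*$. Let $E^{\rm lin}$ be the solution of
$$
E^{\rm lin}+B*E^{\rm lin}=S .
$$

\subsection{Growth of the linear solution}

\begin{lem}\label{lem-lin}
One can choose $g$ so that, for some integer $m\ge0$ and some $C_1,c_1,L>0$,
\begin{equation}\label{lingrowth}
\|E^{\rm lin}(t)\|\le C_1(1+t)^me^{\lambda_*t}\quad(t\ge0),\qquad\sup_{[t-L,t]}\|E^{\rm lin}\|\ge c_1(1+t)^me^{\lambda_*t}\quad(t\text{ large}).
\end{equation}
\end{lem}

\begin{proof}
Let $\lambda_0$ be a pole with $\Re\lambda_0=\lambda_*$. Since $\A(\lambda_0)$ has index zero, there is a nonzero $\na\chi\in\X$, with $\chi\in H^1_{\rm loc}$, that annihilates its range for the bilinear $L^2$ pairing. Set $\zeta=\int_0^\infty e^{-\lambda_0t}\chi(X_t)\,dt$. By \eqref{flow}, $\zeta\in L^2_{\rm loc}$, and $(\lambda_0-T)\zeta=\chi$. The pairing of the Laplace transform $\widehat S(\lambda_0)$ with $\na\chi$ is $-\iint gF_*\zeta$.

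Suppose that this pairing vanishes for all admissible $g$. Then $\zeta$ is constant on the open set $\{F_*>0\}$, and hence so is $\chi$. This set projects onto all of $\R^d$: by Lemma~\ref{lem-fast}, $F_*(x,v)=\mu(V_{+\infty})>0$ when $|v|$ is large. So $\na\chi=0$, a contradiction. We can therefore fix $g$ such that $\widehat S(\lambda_0)$ is not in the range of $\A(\lambda_0)$. Then $\widehat E^{\rm lin}=\A^{-1}\widehat S$ has a pole at $\lambda_0$.

Choose $\sigma_-\in(0,\lambda_*)$ such that no pole of $\A^{-1}$ has real part in $[\sigma_-,\lambda_*)$. Let $P(t)=\sum_je^{z_jt}P_j(t)$ be the inverse Laplace transform of the principal parts of $\widehat E^{\rm lin}$ on the line $\Re\lambda=\lambda_*$. The $P_j$ are polynomials with values in $\X$, not all zero, and we let $m$ be their largest degree. By \eqref{Alarge}, $\widehat E^{\rm lin}-\widehat P$ is in the Hardy space $H^2$ of the half-plane $\Re\lambda>\sigma_-$. Thus
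$$
e^{-\sigma_-t}(E^{\rm lin}-P)\in L^2(\R_+;\X).
$$
Inserting this in $E^{\rm lin}=S-B*E^{\rm lin}$, with $\|B_s\|\le Cs$, gives the upper bound.

Up to an error $O(1/t)$, the function $t^{-m}e^{-\lambda_*t}P(t)$ is a nonzero trigonometric polynomial. If $L$ is large, the $L^2$ norm of such a polynomial on every interval of length $L$ is bounded from below. This gives the lower bound.
\end{proof}

\subsection{Nonlinear estimates}

Set $Y(t)=\delta(1+t)^me^{\lambda_*t}$, so that
\begin{equation}\label{Y}
Y(s)\le e^{-\lambda_*(t-s)}Y(t)\qquad\text{for }s\le t .
\end{equation}
Let $\eta_0\in(0,1)$ be a small constant to be fixed, and define $T_\delta$ by $Y(T_\delta)=\eta_0$. Then $T_\delta\le C|\log\delta|$. We work on an interval $[0,T_1]\subset[0,T_\delta]$ on which the solution exists and satisfies
\begin{equation}\label{boot}
\|E(t)\|\le2C_1Y(t),\qquad\int_0^t\|E(s)\|_{L^\infty}\,ds\le1 .
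\end{equation}
The constants below do not depend on $\delta$, $\eta_0$ or $T_1$.

\medskip
\noindent{\it Step 1: the $L^\infty$ bound.} Let $z=\sup_{[0,T_1]}\|E\|_{L^\infty}/Y$. By \eqref{Duh}, \eqref{flow} and \eqref{Y}, we have $\|\rho(t)\|_{L^\infty}\le C(1+z)Y(t)$. Then \eqref{ell} gives $z\le C\ell(1+z)+C\ell^{-d/2}$. Taking $\ell$ small, we obtain
\begin{equation}\label{Linf}
\|E(t)\|_{L^\infty}\le CY(t),\qquad\int_0^t\|E(s)\|_{L^\infty}\,ds\le CY(t).
\end{equation}

\medskip
\noindent{\it Step 2: comparison of the flows.} Let $\Lambda=1+\|\na^2\phi_*\|_{L^\infty}$. The Gronwall inequality and \eqref{Linf} give $|X^E_{t,s}-X_{t-s}|\le Ce^{\Lambda(t-s)}Y(t)$. By \eqref{flow}, the same difference is at most $C\la v\ra(t-s)$. Interpolating with the exponent $\beta=\min(1,\lambda_*/(2\Lambda))$, we get
$$
|X^E_{t,s}-X_{t-s}|\le C\la v\ra\,(1+t-s)\,e^{\lambda_*(t-s)/2}\,Y(t)^\beta .
$$
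Let $M$ be the Hardy-Littlewood maximal function of $|\na\chi|$. It satisfies $\|M\|_{L^2}\le C\|\na\chi\|$ and
$$
|\chi(x)-\chi(y)|\le C|x-y|\,\big(M(x)+M(y)\big),
$$
see for instance \cite{CDL}. We insert these bounds in \eqref{Bdef}, and use \eqref{Fdec} and the estimate \eqref{flow} for both flows. This yields
$$
\|B^E_{t,s}-B_{t-s}\|\le C(1+t-s)e^{\lambda_*(t-s)/2}Y(t)^\beta,\qquad\|S^E(t)-S(t)\|\le C(1+t)e^{\lambda_*t/2}Y(t)^\beta .
$$
By \eqref{VoltNL}, \eqref{Y} and \eqref{boot}, the difference $w=E-\delta E^{\rm lin}$ therefore solves
\begin{equation}\label{weq}
w+B*w=\mathcal R,\qquad\|\mathcal R(t)\|\le CY(t)^{1+\beta}.
\end{equation}

\medskip
\noindent{\it Step 3: the remainder.} Let $\sigma_+=(1+\beta/2)\lambda_*$. The function $\A^{-1}$ is holomorphic and bounded in $\Re\lambda\ge\sigma_+$. Replacing $\mathcal R$ by zero after time $t$ does not change $w$ on $[0,t]$. So the Plancherel theorem and \eqref{Y} give
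$$
\int_0^te^{-2\sigma_+s}\|w(s)\|^2\,ds\le C\int_0^te^{-2\sigma_+s}Y(s)^{2+2\beta}\,ds\le Ce^{-2\sigma_+t}Y(t)^{2+2\beta}.
$$
Returning to \eqref{weq} and using $\|B_s\|\le Cs$, we find
\begin{equation}\label{wbound}
\|w(t)\|\le CY(t)^{1+\beta}\le C\eta_0^\beta\,Y(t).
\end{equation}

\subsection{End of the proof}
Fix $\eta_0$ small. Then \eqref{lingrowth}, \eqref{Linf} and \eqref{wbound} strictly improve \eqref{boot}. By Lemma~\ref{lem-lwp}, the solution exists on $[0,T_\delta]$ and these bounds hold there.

We may also assume that $C\eta_0^\beta\le c_1/2$ in \eqref{wbound}. For small $\delta$, Lemma~\ref{lem-lin} then provides $t_1\in[T_\delta-L,T_\delta]$ with $\|E(t_1)\|\ge c_1\eta_0/2$. Choose $\tau>0$ such that $2C_1e^{-\lambda_*\tau}\le c_1/4$. By \eqref{Y} and \eqref{boot}, $\|E(t_1-\tau)\|\le c_1\eta_0/4$. Hence at some $t\in[t_1-\tau,t_1]$,
$$
\|\pa_tE(t)\|\ge\eta:=\frac{c_1\eta_0}{4\tau}.
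$$
The current of a localized steady state is in $L^2$ and divergence free, so it is annihilated by $\mathbb P$. By \eqref{Amp}, we thus have $\pa_tE=-\mathbb P\int v\,(F-\widetilde F)\,dv$ for every such state $\widetilde F$. This proves \eqref{escape}.\qed

\section{Proof of Theorem~\ref{thm3}}\label{sec-rig}

\subsection{Solutions that stay localized}
Consider a characteristic as in Lemma~\ref{lem-fast}. The distribution $F$ is constant along it, and $|X(t)-\xi(t)|\to\infty$ as $t\to\pm\infty$. Hence $\mu(V(+\infty))=\mu(V(-\infty))$. Since $\Psi$ is strictly decreasing, the two asymptotic speeds are equal. Integrating
$$
\frac d{dt}\Big(\frac{|V|^2}2-\phi(t,X)\Big)=-\pa_t\phi(t,X)
$$
over $\R$, we obtain $\int_\R\pa_t\phi(t,X(t))\,dt=0$. By \eqref{xray}, the function $\pa_t\phi(t_0,\cdot)$ has zero integral on every line. It therefore vanishes, which proves i).

\subsection{Steady states without excess of particles}
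We write $\phi=\phi_*$. First, $\phi\ge0$. Indeed, at a negative minimum of $\phi$ we would have $H>0$ for all $v$. This would give $\Delta\phi\le\int\Psi(H)\,dv-1<0$ at that point, which is impossible.

Next we derive a virial identity. Let $\Pi=\int v\otimes v\,F_*\,dv$ and $P_0=\frac1d\int|v|^2\mu\,dv$. By \eqref{loc}, $\Pi-P_0I$ is integrable. Multiplying the Vlasov equation by $v$ and integrating gives $\na\cdot\Pi=(1+\Delta\phi)\na\phi$. We test this against $x$, truncated at a large radius that we send to infinity:
$$
\int\operatorname{tr}(\Pi-P_0I)\,dx=d\int\phi\,dx-\frac{d-2}2\int|\na\phi|^2\,dx .
$$
The function $K(x)=\int HF_*\,dv$ equals $\frac12\operatorname{tr}\Pi-\phi(1+\Delta\phi)$. Consequently
\begin{equation}\label{virial}
\int\Big(K-\frac d2P_0-\frac{d-2}2\phi\Big)\,dx=\frac{6-d}4\int|\na\phi|^2\,dx .
\end{equation}

We claim that the integrand on the left is nonpositive. We have $HF_*\le0$ on $\{H\le0\}$, and $HF_*\le H\Psi(H)$ on $\{H>0\}$. Taking $h=H$ as the radial variable, with $c_d=2^{d/2-1}|\mathbb S^{d-1}|$, we get
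$$
K\le c_d\int_0^\infty h\Psi(h)\,(h+\phi)^{\frac d2-1}\,dh\le c_d\int_0^\infty\Psi(h)\Big(h^{\frac d2}+\frac{d-2}2\,\phi\,h^{\frac d2-1}\Big)dh=\frac d2P_0+\frac{d-2}2\phi .
$$
The second inequality is the concavity of $h^{d/2-1}$ for $2\le d\le4$. This proves the claim. By \eqref{virial}, $\phi=0$, and so $F_*=\mu$.\qed

\section{Appendix: existence of localized steady states}

We prove Theorem~\ref{thm4} by placing a one-dimensional hole of amplitude $a$ on a sphere of large radius $R$. A profile that changes sign in the tangential velocity is used to balance the radial forces. Layers of this kind are familiar for semilinear elliptic equations \cite{AMN}.

\medskip
\noindent{\it The planar profile.} Let $N(\phi)=\int\Psi(|v|^2/2-\phi)\,dv$, so that $N(0)=1$ and $N'>0$. Set
$$
W_a(\Phi)=\frac{N(a\Phi)-1}a,\qquad\kappa^2=N'(0).
$$
Then $W_a(\Phi)\to\kappa^2\Phi$ in $C^1_{\rm loc}$ as $a\to0$. Take a nonzero function $g_0\ge0$ in $C_c^\infty((-2,-1))$ and define
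$$
n(\Phi)=\int_\R g_0\Big(\frac{u^2}2-\Phi\Big)du,\qquad\mathcal M(\Phi)=\int_0^\Phi n .
$$
Both functions vanish for $\Phi\le1$. By Sard's theorem, after multiplying $g_0$ by a constant we may assume that $\kappa^2/2$ is a regular value in the range of $\mathcal M(\Phi)/\Phi^2$. The first positive zero of $\kappa^2\Phi^2/2-\mathcal M(\Phi)$ is then simple. So the equation
$$
\Phi_0''=\kappa^2\Phi_0-n(\Phi_0)
$$
has an even positive solution that decreases to zero on $\R_+$, with $\Phi_0(0)>1$. Define $s_0>0$ by $\Phi_0(s_0)=1/2$.

\medskip
\noindent{\it The ansatz.} For $|\sigma|\le1$, choose smooth functions $\vartheta_\sigma$, affine in $\sigma$ and vanishing on $[1,\infty)$, such that
$$
\int_{\R^{d-1}}\vartheta_\sigma(|w|^2)\,dw=1,\qquad\int_{\R^{d-1}}|w|^2\,\vartheta_\sigma(|w|^2)\,dw=\sigma .
$$
Let $\eps>0$ be small, $R=1/(\eps a)$, $r=|x|$ and $s=r-R$. Let $J^2=|x|^2|v|^2-(x\cdot v)^2$ be the squared angular momentum. We look for $\phi_*=a\Phi(r)$ and $F_*=\Psi(H)+G$, with
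$$
G=-\sqrt a\;g_0\Big(\frac1a\Big(H-\frac{J^2}{2R^2}\Big)\Big)\,\vartheta_\sigma\Big(\frac{J^2}{R^2}\Big)\,\mathbf 1_{|s|<s_0}.
$$
Write $v=\sqrt a\,u\,x/r+(R/r)\,w$ with $w\perp x$. Then $J=R|w|$, and the argument of $g_0$ is $u^2/2-\Phi-|w|^2q$, where
$$
q=\frac{1-R^2/r^2}{2a}=\eps s+O(\eps/R)\qquad\text{for }|s|\le s_0 .
$$
Suppose that $\Phi+|q|<1$ near $s=\pm s_0$. Then $G$ vanishes there, so it is smooth. Being locally a function of $H$ and $J^2$, it satisfies $TG=0$. The Poisson equation becomes
\begin{equation}\label{ODE}
\Phi''+\frac{d-1}r\Phi'=W_a(\Phi)-\mathbf 1_{|s|<s_0}\Big(\frac Rr\Big)^{d-1}\int_{\R^{d-1}}n\big(\Phi+|w|^2q\big)\,\vartheta_\sigma(|w|^2)\,dw .
\end{equation}
We solve it by shooting in $\sigma$, following the energy
$$
\mathcal I=\frac12\Phi'^2-\int_0^\Phi W_a+\mathcal M(\Phi).
$$
Outside the layer $|s|<s_0$, and as long as $\Phi\le1$, we have $\mathcal I'=-\frac{d-1}r\Phi'^2$.

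\medskip
\noindent{\it The interior.} The regular solutions of $\Delta\Phi=W_a(\Phi)$ with $\Phi(0)\in(0,1/2)$ are increasing. The radius at which they reach $1/2$ depends continuously on $\Phi(0)$ and takes every positive value. We fix one with $\Phi(R-s_0)=1/2$. It does not depend on $\sigma$.

Since $\mathcal I\le\mathcal I(0)\le0$, we have $0\le\Phi'\le C\Phi$. The identity
\begin{equation}\label{flux}
r^{d-1}\Phi'(r)=\int_0^rW_a(\Phi(\tau))\,\tau^{d-1}\,d\tau,
\end{equation}
taken at $r=R-s_0$, gives $\Phi(R/2)\le C/R$. So $|\mathcal I(R/2)|\le C/R^2$. Between $R/2$ and $R-s_0$, the energy decreases by at most $\frac CR\int\Phi\Phi'\,dr\le C/R$. Thus $\mathcal I(R-s_0)=O(1/R)$.

\medskip
\noindent{\it The layer.} It follows that $\Phi'(R-s_0)\to\Phi_0'(-s_0)$ as $(a,\eps)\to0$. By continuous dependence, $\Phi(R+\cdot)\to\Phi_0$ in $C^1([-s_0,s_0])$, uniformly in $\sigma$. In particular $\Phi+|q|<1$ near $s=\pm s_0$, and $\Phi'(R+s_0)<0<\Phi(R+s_0)$.

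A Taylor expansion in \eqref{ODE} gives, in the layer,
$$
\mathcal I'=-\eps\sigma s\,n'(\Phi)\Phi'+O(\eps^2+1/R).
$$
We integrate by parts and use $1/R=\eps a$:
$$
\mathcal I(R+s_0)=\eps\Big(\sigma\int_{-s_0}^{s_0}n(\Phi(R+s))\,ds+O(\eps+a)\Big).
$$
The integral tends to $\int n(\Phi_0)\,ds>0$. We now fix $\eps$ small. For all small $a$, we obtain $\pm\mathcal I(R+s_0)\ge c\eps$ when $\sigma=\pm1$.

\medskip
\noindent{\it The exterior.} As long as $\Phi'<0<\Phi$, we have $\Phi''\ge W_a(\Phi)>0$. So $|\Phi'|$ is bounded, and $\mathcal I$ decreases in total by at most $C/R=C\eps a$.
\begin{itemize}
\item For $\sigma=1$, the energy stays above $c\eps/2$. Hence $\Phi'$ stays away from zero, and $\Phi$ reaches zero first.
\item For $\sigma=-1$, the energy stays below $-c\eps$. Hence $\Phi$ stays away from zero, and $\Phi'$ reaches zero first.
\end{itemize}
Both crossings are transversal, so the two behaviors occur on disjoint open sets of values of $\sigma$. For some $\sigma\in(-1,1)$, we therefore have $\Phi'<0<\Phi$ on $[R+s_0,\infty)$.

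For this value of $\sigma$, the inequality $\Phi''\ge W_a(\Phi)$ forces $\Phi$ and $\Phi'$ to tend to zero. Thus $\mathcal I$ decreases to zero, so it is nonnegative and $\Phi'\le-c\Phi$. We conclude that $\Phi\le Ce^{-cs}$. The derivatives of $\Phi$ satisfy the same bound, by convexity and by \eqref{ODE}. This proves \eqref{loc}.

\medskip
\noindent{\it Size of the solution.} The function $G$ is supported in $|v|\le2$, on a set of measure at most $C\sqrt a\,R^{d-1}$, and $|G|\le C\sqrt a$. In particular $F_*>0$ for small $a$. From \eqref{flux}, the bound $\Phi'\le C\Phi$ in the interior and the decay in the exterior, we get
$$
\|\Phi\|_{L^\infty}\le C,\qquad\|\Phi\|_{L^1(\R^d)}+\|\na\Phi\|_{L^2(\R^d)}^2\le CR^{d-1}.
$$
Moreover $|\Psi(H)-\mu|\le Ca\,|\Phi|\,\la v\ra^{-d-3}$, so $\|F_*-\mu\|_{L^\infty}\le C\sqrt a$. When $d=2$, we have $R^{d-1}=C/a$, and for $1<p<\infty$
$$
\|G\|_{L^p}^p\le Ca^{(p-1)/2},\qquad\|\Psi(H)-\mu\|_{L^p}^p\le Ca^{p-1},\qquad\|\na\phi_*\|_{L^2}^2\le Ca .
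$$
For the Maxwellian, $\Psi(H)=e^{a\Phi}\mu$, so $|F_*/\mu-1|\le C\sqrt a$. The entropy density is at most $(F_*-\mu)^2/\mu$, which gives $\mathcal H(F_*)\le C\sqrt a$ when $d=2$. The proof of Theorem~\ref{thm4} is complete.\qed

\end{document}
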